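\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cU}{\mathcal U}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem*{prob}{Open Problem}

\title{\bf Counting small fractional parts: arbitrary denominators, moving targets, and GCD sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $(a_n)_n$ be any sequence of distinct positive integers and $(I_n)_n$ any sequence of arcs of the circle. We prove that, for almost every $\alpha$, the number of $n\le N$ with $a_n\alpha\in I_n$ is asymptotic to $\sum_{n\le N}|I_n|$ once this sum exceeds $\exp(C(\log\log N)^2)$. This is best possible apart from the value of $C$, and determines the order of the threshold in a problem going back to Cassels and LeVeque. The classical approach through GCD sums requires the sum to be of size $\exp((\log N)^{1/2+o(1)})$. The main step is a Kakeya-type bound for the multiplicity with which arbitrarily translated arithmetic progressions can overlap.
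\end{abstract}

\section{Introduction and statement of results}

\subsection{The frequency of small fractional parts}

By a theorem of Weyl, $(a_n\alpha)_n$ is uniformly distributed in $\T=\mathbb R/\Z$ for almost every $\alpha$ whenever the $a_n$ are distinct positive integers. Diophantine approximation leads one to replace the fixed test arc by arcs $I_n\subseteq\T$ that may shrink and move. Write
\[
\cN(N,\alpha):=\#\{n\le N: a_n\alpha\in I_n\},\qquad \Psi(N):=\sum_{n\le N}|I_n|.
\]
The expected counting law is
\begin{equation}\label{law}
\cN(N,\alpha)\sim\Psi(N)\qquad\text{for Lebesgue almost every }\alpha.
\end{equation}
For some sequences $\Psi(N)\to\infty$ is enough. Schmidt \cite{Sch} proved this for polynomial sequences and nested arcs, and Philipp \cite{Ph} for geometric sequences and arbitrary arcs. The example of Duffin and Schaeffer \cite{DS} shows that divergence does not suffice in general.

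We consider the question, which goes back to work of Cassels \cite{Ca} and LeVeque \cite{L3,L4}, of how large $\Psi(N)$ has to be for \eqref{law} to hold for \emph{all} sequences and \emph{all} arcs.

\subsection{The threshold for the counting law}

Our main result assumes nothing about the growth or order of the $a_n$, or about the lengths or positions of the arcs.

\begin{thm}\label{main}
There is an absolute constant $C$ with the following property. Let $(a_n)_n$ be distinct positive integers and let $(I_n)_n$ be arcs in $\T$. Then for $N\ge3$, with an absolute implied constant,
\begin{equation}\label{L1}
\int_0^1|\cN(N,\alpha)-\Psi(N)|\,d\alpha\ll\frac{\Psi(N)}{(\log N)^{10}}+\exp\big(C(\log\log N)^2\big).
\end{equation}
Moreover, for almost every $\alpha$, as $N\to\infty$,
\begin{equation}\label{ae}
\cN(N,\alpha)=\Psi(N)+O\left(\frac{\Psi(N)}{\log(\Psi(N)+2)}+\exp\big(C(\log\log N)^2\big)\right).
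\end{equation}
\end{thm}

In particular, \eqref{law} holds if $\Psi(N)\ge\exp(2C(\log\log N)^2)$ for all large $N$. A variant of the Duffin--Schaeffer example shows that only the constant can be improved.

\begin{thm}\label{sharp}
There are an increasing sequence of positive integers $(a_n)_n$, arcs $(I_n)_n$ and integers $N_j\to\infty$ such that $\Psi(N_j)\exp(-\frac15(\log\log N_j)^2)\to\infty$, while $\cN(N_j,\alpha)=o(\Psi(N_j))$ for almost every $\alpha$.
\end{thm}

Theorem \ref{main} also gives uniform approximation with a moving target.

\begin{cor}\label{unif}
There is an absolute constant $C'$ with the following property. Let $(a_n)_n$ be distinct positive integers and let $(\gamma_n)_n$ be real numbers. For almost every $\alpha$ and all large $N$ there is $n\in(N/4,N]$ with
\[
\|a_n\alpha-\gamma_n\|\le\frac{\exp(C'(\log\log N)^2)}{N}.
\]
\end{cor}

\subsection{Earlier bounds and the role of GCD sums}

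The classical method bounds the variance of $\cN(N,\cdot)$ by a weighted form of the sum $\sum_{m,n\le N}\gcd(a_m,a_n)/\sqrt{a_ma_n}$; see \cite[Chapter 3]{Ha}. After LeVeque, progress came from estimates for such sums by Dyer and Harman \cite{DH}, by Aistleitner, Berkes and Seip \cite{ABS}, by Bondarenko and Seip \cite{BS15,BS17}, and by de la Bret\`eche and Tenenbaum \cite{BT}. These give \eqref{law} when
\begin{equation}\label{old}
\Psi(N)\ge\exp\left(C\sqrt{\frac{\log N\log\log\log N}{\log\log N}}\right).
\end{equation}
As far as we know, this was the weakest sufficient condition for arbitrary arcs. Since the GCD estimates are sharp, the variance alone cannot go further.

More is known when the target does not move. For the target $0$ one has the theorem of Koukoulopoulos and Maynard \cite{KM} and its quantitative form \cite{KMY}. Building on these and on \cite{AEM}, Hauke-Treuer and Munsch \cite{HM} showed that, for every sequence and almost every $\alpha$, one has $\|a_n\alpha\|\le1/n$ infinitely often. They also obtained the uniform rate $(\log N)^{2+\eps}/N$, which is stronger than the case $\gamma_n=0$ of Corollary \ref{unif}. For a fixed real target, a proof of the weak inhomogeneous Duffin--Schaeffer conjecture is given in the preprint \cite{OAI}. Moving targets are studied in \cite{HaR,MR}, where the hypotheses involve the size or the factorization of the denominators. Our proof uses none of these theorems.

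Theorem \ref{sharp} concerns counting, and does not show that the rate in Corollary \ref{unif} is needed for the mere existence of solutions.

\begin{prob}
Find the best constant $C$ in \eqref{ae}, and decide whether Corollary \ref{unif} holds with a fixed power of $\log N$ in the numerator.
\end{prob}

\subsection*{Organization of the paper and notation}

Section \ref{sec:heur} explains the strategy. Section \ref{sec:gcd} treats GCD sums, and Section \ref{sec:overlap} treats exact and approximate overlaps. These are combined in Section \ref{sec:moment} to prove a second moment bound. The results above are deduced in Section \ref{sec:final}.

Throughout, $N$ is sufficiently large, $\lambda$ is Lebesgue measure, and
\[
L:=\log\log N,\qquad \eps:=(\log N)^{-20},\qquad q_r:=\frac q{\gcd(q,r)},\qquad H_q:=\tfrac1q\Z/\Z\subset\T .
\]
Thus $q/r=q_r/r_q$ in lowest terms. Square brackets denote least common multiples. The functions $\omega$ and $\Omega$ count prime factors without and with multiplicity, $\nu_p$ is the $p$-adic valuation, and $\tau_z$ is defined by $\zeta(s)^z=\sum\tau_z(n)n^{-s}$. An integer is $N$-smooth if it has no prime factor above $N$. In Sections \ref{sec:gcd}--\ref{sec:moment} all implied constants are absolute.

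\section{Heuristics and outline of the proof}\label{sec:heur}

This section is only a guide, and nothing later depends on it. Index the arcs by their denominators, suppose they all have length $\psi$, and put $A_q=\{\alpha:q\alpha\in I_q\}$. We want to delete a small part of each $A_q$ so that what remains has a small variance.

If all arcs are centred at $0$, the large overlaps lie at fractions $a/q$ for which $\gcd(a,q)$ is atypical. As in \cite{AEM,HM}, one can discard these while looking only at primes below a power of $N$. For moving targets there is no such description, and we argue indirectly. If deletion fails, then there is a \emph{core}: a system of cosets of the groups $H_q$, in each of which a fair proportion of the points lie in $M$ further cosets, with $M$ large.

We run a random walk on the core, stepping from a coset to one of its points and then to another coset through that point. Every displacement is rational. While the denominators stay small compared with $1/\psi$, the walk can reach only one coset of each $H_q$. An argument of Rogers then shows that the cosets reached overlap no more than subgroups do. So the walk has $M$ ways to leave a typical point, but only $\exp(O(L^2))$ ways to arrive there. After many steps it has spread further than a weighted GCD sum allows.

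The denominators could grow too fast if the walk picked up large prime factors and dropped them again. A rigidity lemma shows that overlaps of this kind are confined to few residue classes, which we remove beforehand.

\section{Proofs for weighted GCD sums}\label{sec:gcd}

Let $\cM$ be a set of at most $N$ positive integers. Given $q\in\cM$ and a prime $p$, consider those $r\in\cM$ that have the same valuations as $q$ at all primes below $p$. Call the most frequent value of $\nu_p(r)$ among them (the least, in case of a tie) the \emph{predicted exponent}. Let $\cP(q)$ be the set of primes $p$ at which $\nu_p(q)$ differs from the prediction. This is the halving rule of learning theory \cite{Li}. Each wrong prediction at least halves the number of candidates, so
\[
|\cP(q)|\le\log N/\log2 .
\]

\begin{lem}\label{ball}
For all $n\ge1$ and $k>0$, at most $e^{-k/5}|\cM|$ elements $q\in\cM$ satisfy both $|\cP(q)|\ge k$ and $\omega(q_nn_q)\le k/10$.
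\end{lem}

\begin{proof}
Choose $q\in\cM$ uniformly and reveal its valuations in order. Assign to $p$ the factor $(4/3)^{\one[p\in\cP(q)]}2^{-\one[\nu_p(q)\ne\nu_p(n)]}$. If $\nu_p(n)$ is the predicted exponent, this factor is at most $1$. Otherwise it is $4/3$ with conditional probability at most $1/2$, and is at most $2/3$ in all other cases. Hence $(4/3)^{|\cP(q)|}2^{-\omega(q_nn_q)}$ has mean at most $1$, and Markov's inequality applies.
\end{proof}

For $q,r\in\cM$ and $m=q_rr_q$, put
\[
G_z(q,r):=1.1^{\Omega(m)}\big(\tau_z(m)/m\big)^{1/2}\one[m\text{ is $N$-smooth}].
\]
Let $t(q,r)$ be the largest divisor of $m$ with no prime factor in $\cP(q)\cup\cP(r)$. The next proof works one prime at a time; compare \cite{GW,HVW} and the tensor kernel lemma in \cite{OAI}.

\begin{lem}\label{gcd}
There is an absolute constant $C_0\ge1$ with the following property. Let $0<zL\le k$, and let $x_q\ge0$ be supported on $\{q\in\cM:|\cP(q)|\le2k\}$. Then
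\begin{equation}\label{gcd1}
\sum_{q,r}x_qx_rG_z(q,r)\le e^{C_0\sqrt{zkL}}\sum_qx_q^2 .
\end{equation}
If $L\le k$, then also
\begin{equation}\label{gcd2}
\sum_{q_rr_q\ N\text{-smooth}}x_qx_r\,\frac{t(q,r)^{1/2}k^{-\omega(t(q,r))}}{(q_rr_q)^{1/2}}\le e^{C_0\sqrt{kL}}\sum_qx_q^2 .
\end{equation}
\end{lem}

\begin{proof}
Let $\theta=\sqrt{zL/k}\le1$. At the cost of a factor $e^{4k\theta}$ we may multiply the $(q,r)$ term by $e^{-\theta(|\cP(q)|+|\cP(r)|)}$.

Fix the valuations of $q$ and $r$ below a prime $p$, and let $i_0,j_0$ be the two predicted exponents. As a function of $(i,j)=(\nu_p(q),\nu_p(r))$, the factor belonging to $p$ is a matrix. In it, every row $i\ne i_0$ and every column $j\ne j_0$ has been multiplied by $e^{-\theta}$. For $p>N$ this matrix is diagonal and has norm at most $1$. For $p\le N$, the row and column sums of its off-diagonal part are at most
\[
s_p:=2\sum_{d\ge1}1.1^d\big(\tau_z(p^d)/p^d\big)^{1/2}.
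\]
By Cauchy--Schwarz, $s_p^2\le17(y_p-1)$, where $y_p=(1-1.5/p)^{-z}$.

Suppose $i_0=j_0$. Test the matrix against two non-negative unit vectors whose norms off this coordinate are $a$ and $b$. The diagonal contributes at most
\[
\sqrt{(1-a^2)(1-b^2)}+e^{-2\theta}ab\le1-\theta(a^2+b^2)/4,
\]
and the rest contributes at most $s_p(a+b)$. So the norm is at most $1+2s_p^2/\theta$.

Suppose $i_0\ne j_0$. Then all diagonal entries are at most $e^{-\theta}\le1-\theta/2$. Even if $\theta/4$ is added to the $(i_0,j_0)$ entry, the norm is at most $1-\theta/4+s_p\le1+s_p^2/\theta$.

In both cases Bernoulli's inequality bounds the norm by $y_p^{34/\theta}$. Now restrict $q$ and $r$ to two classes with prescribed valuations below $p$, and keep only the factors belonging to primes $\ge p$. By downward induction on $p$, the resulting sum is at most the product of the norm bounds for these primes, times the $\ell^2$ norms of $x$ on the two classes. Since $\sum_{p\le N}\log y_p\ll zL$, we obtain the constant $\exp(4k\theta+O(zL/\theta))$. This proves \eqref{gcd1}.

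For \eqref{gcd2} take $z=1$. The primes dividing $t(q,r)$ are exactly those with $(i,j)=(i_0,j_0)$ and $i_0\ne j_0$. We have seen that their factors may be replaced by $1/k\le\theta/4$.
\end{proof}

\section{Proofs for exact and approximate overlaps}\label{sec:overlap}

\subsection{Cosets in a cyclic group}

In this subsection $\Gamma$ is a finite subgroup of $\T$ containing all the groups and cosets mentioned. The compression in the next proof is the one behind Rogers's theorem on residue classes \cite[p.~242]{HR}; see \cite{HeR} for a version with real residues.

\begin{lem}\label{rogers}
There is $M_0=\exp(O(L^2))$, depending only on $N$, with the following property. For $r$ in a subset of $\cM$, let $\xi_r\subseteq\Gamma$ be a coset of $H_r$ and let $c_r>0$. Then there are $\xi_r^*\subseteq\xi_r$ such that
\[
\sum_rc_r|\xi_r\setminus\xi_r^*|\le\frac\eps4\sum_rc_rr,\qquad
\sum_{r:\,x\in\xi_r^*}c_r\le M_0\max_{r:\,x\in\xi_r}c_r\quad\Big(x\in\bigcup_r\xi_r\Big).
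\]
\end{lem}

\begin{proof}
We find an integer $J=\exp(O(L^2))$ such that every such family satisfies
\begin{equation}\label{excess}
\sum_{x\in\Gamma}\big(\#\{r:x\in\xi_r\}-J\big)^+\le\frac\eps8\sum_rr .
\end{equation}
The lemma then follows with $M_0=4J$: sort the $c_r$ into dyadic ranges, and in each range keep at most $J$ cosets at each point.

Write $\Gamma=\Gamma_p\times\Gamma'$, with $\Gamma_p$ the $p$-part, and replace the $p$-component of each $\xi_r$ by the subgroup of the same size. In each fibre over $\Gamma'$ the sets keep their sizes and become nested. For any family of finite sets, the sum over $x$ of the multiplicity truncated at $J$ is at least the sum of the $J$ largest sizes, with equality for a nested family. So the left side of \eqref{excess} does not decrease. After doing this for every $p$, we may assume that $\xi_r=H_r$.

Remove from $H_r$ those $a/r$ for which $\gcd(a,r)$ has more than $40L$ distinct prime factors up to $N$. The proportion removed is at most $2^{-40L}\prod_{p\le N}(1+1/p)\le\eps/16$. Let $F(x)$ be the remaining multiplicity. Then $\sum_xF(x)^2\le\sum\gcd(r,s)$, where the sum is over pairs sharing a remaining point.

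Pairs for which $r_ss_r$ is not $N$-smooth have $\gcd(r,s)\le(r+s)/N$, and contribute at most $2\sum r$. The other pairs have $\omega(r_ss_r)\le80L$, because $a/r\in H_s$ implies $r_s\mid a$. Take $k=\log N$ and $z=1/k$. Since $\tau_z(p^d)\ge z/d$ and $1.21^d\ge d/2$, these pairs satisfy
\[
\gcd(r,s)=\sqrt{rs/(r_ss_r)}\le(2/z)^{40L}\sqrt{rs}\,G_z(r,s).
\]
Hence \eqref{gcd1} gives $\sum_xF(x)^2\le\exp(O(L^2))\sum r$. As $(F-J)^+\le F^2/J$, we obtain \eqref{excess}.
\end{proof}

For $j\ge0$, let $\Phi_j(m)$ be the probability that $m$ divides a product of $j$ independent uniform residues modulo $m$. Thus $\Phi_0(m)=\one[m=1]$. This function is multiplicative in $m$ and non-decreasing in $j$, and
\begin{equation}\label{Phi}
\Phi_j(mn)\le\Phi_j(m)\le\tau_j(m)/m .
\end{equation}
The last bound is a union bound over the factorizations of $m$ into $j$ factors. For a point or a subset $X$ of $\Gamma$, let $\iota_n(X)$ be the index of $H_n$ in the group generated by $H_n$ and $X$.

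\begin{lem}\label{average}
If $\xi$ is a coset of a subgroup of $\Gamma$ and $x\in\xi$, then
\[
\frac1{|\xi|}\sum_{y\in\xi}\Phi_j(\iota_n(y))\le\Phi_{j+1}(\iota_n(\xi))\le\Phi_{j+1}(\iota_n(x)).
\]
\end{lem}

\begin{proof}
The second inequality holds because $\iota_n(x)\mid\iota_n(\xi)$. For the first, pass to $\Gamma/H_n$ and treat each primary component separately. Suppose the component of $\xi$ generates a group of order $p^a$. If it does not contain $0$, all its elements have order $p^a$, and the average is $\Phi_j(p^a)$. Otherwise it is that group, and the average is $\Phi_{j+1}(p^a)$ by definition.
\end{proof}

\subsection{A rigidity lemma}

\begin{lem}\label{rigid}
There is an absolute constant $C_1\ge1$ with the following property. Let $0<\delta\le1/2$ and $\eta=\delta^{C_1}$. Let $U,V$ be positive integers with $1/\eta\le U\le e^{1/\delta}$, and let $\beta_1,\dots,\beta_U$ be real. On a finite probability space, let $n$ be uniform on $\{1,\dots,V\}$, let $\theta$ be a real random variable, and let $\cU\subseteq\{1,\dots,U\}$ be a random set with $\mathbb E|\cU|\ge\delta U$. Suppose that for every $u\in\cU$ there is an integer $h_u$ with
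\[
|n\beta_u-u\theta-h_u|\le\eta .
\]
Then there are fixed integers $u$, $c$ and $1\le B\le1/\eta$ such that, with probability at least $\eta$, we have $u\in\cU$ and $Bh_u\equiv cn\pmod u$.
\end{lem}

\begin{proof}
We use two elementary facts. The first is a form of a lemma of Vinogradov.

(V) \emph{If $\|n\beta\|\le\kappa<\rho/12$ for at least $\rho V$ integers $1\le n\le V$, then $\|B\beta\|\le\kappa/(\rho V)$ for some integer $1\le B\le1/\rho$.} Indeed, the parallelogram $|x|\le V$, $|x\beta-y|\le\kappa$ contains more than $2\rho V$ integer points. If they were not collinear, Pick's theorem would bound their number by $24\kappa V$. So they are multiples of one vector $(B,A)$, and at least $\rho V$ positive multiples occur.

(P) \emph{Suppose a random subset of $\{1,\dots,U\}$ has at least $\rho U$ elements on an event $E$, and let $W$ be an integer with $8/\rho\le W\le U$. Then it contains some fixed pair $u,u+d$ with $\rho W/16<d\le W$ on a subevent of probability at least $\rho^2\mathbb P(E)/8$.} Indeed, split $\{1,\dots,U\}$ into at most $2U/W$ intervals of length at most $W$. A set of size $v\ge\rho U$ has at least $v\rho W/2$ ordered pairs lying in a common interval. At most $v\rho W/4$ of them are at distance $\le\rho W/16$. There are at most $UW$ choices of $(u,d)$, and the claim follows.

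Write $X\lesssim Y$ if $X\le\delta^{-O(1)}Y$, with an exponent independent of $C_1$. Call an event \emph{large} if its probability is $\gtrsim1$. On a large event, $n$ takes $\gtrsim V$ values. We take $C_1$ large compared with all these exponents.

\emph{Step 1.} The event that $|\cU|\ge\delta U/2$ and $n\ge\delta V/4$ is large. By (P) with $W=\lceil16/\delta\rceil$, on a large subevent $E$ the set $\cU$ contains a fixed pair $u_0,u_0+d_0$ with $d_0\lesssim1$. Put $x=\beta_{u_0+d_0}-\beta_{u_0}$. On $E$ we have $|d_0\theta-nx-j|\le2\eta$ for an integer $j$. Set $y=(d_0\theta-nx-j)/n$. Replace $\beta_u$ by $d_0\beta_u-ux$ and $h_u$ by $d_0h_u+uj$. It suffices to prove the conclusion for the new $h_u$, with $B\lesssim1$ and on a large event. On $E$ we now have
\begin{equation}\label{normal}
|y|\lesssim\eta/V,\qquad|n(\beta_u-uy)-h_u|\lesssim\eta\quad(u\in\cU).
\end{equation}

\emph{Step 2.} Take an independent second sample $(n',y',\cU')$. By Cauchy--Schwarz, the event that both samples lie in $E$ and $|\cU\cap\cU'|\gtrsim U$ is large. We claim that $|y-y'|\le\Delta_0:=\sqrt\eta/(UV)$ on at least half of it.

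Suppose not. Since $\log U\le1/\delta$, there is $\Delta$ with $\Delta_0\le\Delta\lesssim\eta/V$ such that $\Delta<|y-y'|\le2\Delta$ on a large subevent. Fix the second sample so that this event remains large. Put $W=\lfloor\sqrt\eta/(\Delta V)\rfloor$, so that $\eta^{-1/2}\lesssim W\le U$. By (P), on a further large subevent $\cU\cap\cU'$ contains a fixed pair $u,u+d$ with $W\lesssim d\le W$. With $\beta=\beta_{u+d}-\beta_u-dy'$, \eqref{normal} gives there
\[
\|n\beta-nd(y-y')\|\lesssim\eta,\qquad\|n'\beta\|\lesssim\eta,\qquad\sqrt\eta\lesssim|nd(y-y')|\le2\sqrt\eta .
\]
By (V), $\|B\beta\|\lesssim\sqrt\eta/V$ for some $B\lesssim1$. Hence $n'\|B\beta\|=\|n'B\beta\|\lesssim\eta$, and so $\|B\beta\|\lesssim\eta/V$. It follows that $\|Bnd(y-y')\|\lesssim\eta$. But $\sqrt\eta\lesssim|Bnd(y-y')|\lesssim\sqrt\eta$. For large $C_1$ this is a contradiction, which proves the claim.

\emph{Step 3.} Fix $y'$ and then $u$ so that $|y-y'|\le\Delta_0$ and $u\in\cU$ on a large subevent of $E$. There $|n(\beta_u-uy')-h_u|\le2\sqrt\eta$. By (V), there are integers $B\lesssim1$ and $c$ with $|B(\beta_u-uy')-c|\lesssim\sqrt\eta/V$. Thus $|Bh_u-cn|<1$ on this event, and so $Bh_u=cn$.
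\end{proof}

\section{Proof of the second moment bound}\label{sec:moment}

Let $\cM$ be as before and let $1/N\le\psi\le1$. For $q\in\cM$ let $I_q$ be an arc with centre $\gamma_q$ and length in $(\psi/2,\psi]$. Put $A_q=\{\alpha\in\T:q\alpha\in I_q\}$. Let $\Psi\ge1$ satisfy $\psi|\cM|\le2\Psi$.

\begin{prop}\label{moment}
There is an absolute constant $C_2\ge1$ with the following property. Let
\[
k\ge k_0:=C_2L^3+100\log\Psi,\qquad\cQ=\{q\in\cM:k\le|\cP(q)|<2k\},\qquad\mu=\sum_{q\in\cQ}\lambda(A_q).
\]
Then there are measurable $A_q^*\subseteq A_q$ with $\lambda(A_q^*)\ge(1-2\eps)\lambda(A_q)$ and
\[
\sum_{q,r\in\cQ}\lambda(A_q^*\cap A_r^*)\le\mu^2+\exp(O(L^2))\mu .
\]
\end{prop}

\subsection{Prerequisites}

The set $A_q$ is a union of cosets of $H_q$. Multiplication by $r$ maps each of them evenly onto a coset of $H_{q_r}$, which has at most $q_r|I_r|+1$ points in $I_r$. Hence
\begin{equation}\label{overlap}
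\lambda(A_q\cap A_r)\le\lambda(A_q)\lambda(A_r)+\frac\psi{\max(q_r,r_q)} .
\end{equation}
If $\psi\max(q_r,r_q)<1$, then $A_r$ contains a proportion at most $1/q_r$ of each coset of $H_q$, and the first term on the right can be omitted.

We may assume that $\cQ$ is non-empty, so $k\le2\log N$. Put
\begin{gather*}
T_1=11C_0\sqrt{kL},\qquad K=e^{10LT_1},\qquad\delta=K^{-8},\qquad U_0=\delta^{-2C_1-1},\\
T=\frac k{1000L},\qquad Z=e^{k/1000}.
\end{gather*}
Then $K\ge1/\eps$ and $(2k+1)^{T_1}\le K^{1/5}$. Since $LT_1/k\le11C_0/\sqrt{C_2}$, for large $C_2$ we also have
\begin{equation}\label{params}
T_1\le T,\qquad U_0K^2\le Z,\qquad e^{-k/20}\le\delta^{C_1}.
\end{equation}

Call two distinct elements $q,r\in\cQ$ \emph{close} if
\[
\Omega(q_rr_q)\le T_1,\qquad t(q,r)\le K,\qquad\psi\max(q_r,r_q)\le e^{-k/20}.
\]
Close pairs have $q_r,r_q\le N$.

\begin{lem}\label{far}
The sum of $1/\max(q_r,r_q)$ over the pairs $q\ne r$ in $\cQ$ that are not close is at most $4|\cQ|$.
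\end{lem}

\begin{proof}
Pairs with $\max(q_r,r_q)>N$ contribute at most $|\cQ|$. Among the others, those with $\Omega(q_rr_q)>T_1$ contribute at most $1.1^{-T_1}e^{C_0\sqrt{kL}}|\cQ|\le|\cQ|$, by \eqref{gcd1}. Now suppose $\Omega(q_rr_q)\le T_1$. By \eqref{gcd2}, pairs with $t(q,r)>K$ contribute at most $k^{T_1}K^{-1/2}e^{C_0\sqrt{kL}}|\cQ|\le|\cQ|$. By Lemma \ref{ball}, pairs that violate the last condition contribute at most $\psi e^{k/20}e^{-k/5}|\cM||\cQ|\le|\cQ|$.
\end{proof}

For an ordered close pair $(q,r)$ write
\[
q_r=ub,\qquad r_q=nd,
\]
where $u$ is the largest divisor of $q_r$ composed of primes in $\cP(q)$, and $n$ is the largest divisor of $r_q$ composed of primes in $\cP(r)$. The number $d$ is a product of at most $T_1$ primes from $\cP(q)$ and a divisor of $t(q,r)$. So, given $q$, there are at most $K$ possibilities for $u$ and $K^2$ for $d$. The same holds for $n$ and $b$, given $r$.

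Call the pair \emph{tame} if $u,n\le U_0$, and \emph{wild} otherwise. Both notions are symmetric. By \eqref{params},
\begin{equation}\label{list}
\text{for each $q$, the number $r_q$ takes at most $Z$ values over the tame pairs $(q,r)$.}
\end{equation}

\begin{lem}\label{wild}
There are $A_q'\subseteq A_q$ with $\lambda(A_q')\ge(1-\eps)\lambda(A_q)$ and
\[
\sum_{(q,r)\ \mathrm{wild}}\lambda(A_q'\cap A_r')\ll\psi|\cQ| .
\]
\end{lem}

\begin{lem}\label{tame}
There are $A_q''\subseteq A_q$ with $\lambda(A_q'')\ge(1-\eps)\lambda(A_q)$ and
\[
\sum_{(q,r)\ \mathrm{tame}}\lambda(A_q''\cap A_r'')\le\exp(O(L^2))\psi|\cQ| .
\]
\end{lem}

Proposition \ref{moment} follows from \eqref{overlap} and these three lemmas on taking $A_q^*=A_q'\cap A_q''$, since $\psi|\cQ|\le2\mu$. It remains to prove the last two.

\subsection{The proof of Lemma \ref{wild} about wild pairs}

By symmetry it suffices to treat close pairs with $u>U_0$ and $A_q\cap A_r\ne\emptyset$. The \emph{type} of such a pair is $(g,d,U,V,W)$. Here $g=q/u$, and $U,V,W$ are the least powers of two that are at least $u,n,b$, respectively. Within a type, the pair is determined by $(u,n,b)$, because
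\[
q=gu,\qquad r=gnd/b .
\]
A given $q$ is the first member of pairs of at most $K^3(2\log N)^2\le K^4$ types. Given $r$, a type in which $r$ occurs as second member is determined by $n,b,d,U$. So the sum of $1/d$ over these types is also at most $K^3(2\log N)^2\le K^4$.

The \emph{numerator} of $\alpha\in A_q$ is the integer $a$ with $|q\alpha-\gamma_q-a|\le\psi/2$, taken modulo $q$. If $\alpha$ also lies in $A_r$, with numerator $a'$, then $h=q_ra'-r_qa$ satisfies
\begin{equation}\label{h}
|nd\gamma_q-ub\gamma_r-h|\le e^{-k/20},\qquad nda\equiv-h\pmod u .
\end{equation}
The first relation determines $h$, and $\gcd(nd,u)=1$. So $a\bmod u$ depends only on the pair, and we call it the \emph{class} of the pair.

For a given $q$ and a given type, call a class \emph{popular} if it belongs to at least $\delta^{2C_1}VW$ pairs $(q,r)$ of that type. There are at most $\delta^{-2C_1}$ popular classes. Let $A_q'$ consist of those $\alpha\in A_q$ whose numerator lies in no popular class of any type. The proportion removed is at most $K^4\delta^{-2C_1}/U_0=K^{-4}\le\eps$. Pairs with a popular class now contribute nothing.

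Fix a type, and let $E$ be the number of its pairs whose class is not popular. We claim that $E<\delta UVW$. Otherwise choose $(n,b)$ uniformly from $\{1,\dots,V\}\times\{1,\dots,W\}$, and let $\cU$ be the set of $u$ for which $(u,n,b)$ gives one of these pairs. Put $\beta_u=d\gamma_{gu}$ and $\theta=b\gamma_{gnd/b}$, with the value $0$ where these are undefined. We have $\delta^{-C_1}\le U\le2N\le e^{1/\delta}$, so by \eqref{params} and \eqref{h}, Lemma \ref{rigid} applies. It gives one $q=gu$ and at least $\delta^{C_1}VW$ of these pairs $(q,r)$ whose classes satisfy $Bda\equiv-c\pmod u$. This congruence has at most $B\le\delta^{-C_1}$ solutions. So one of these classes is popular, a contradiction.

Suppose that $n_1$ integers occur as first members, and $n_2$ as second members, of pairs of this type. Then $E\le n_1n_2$, and hence $E\le(\delta UVWn_1n_2)^{1/2}$. Each pair has
\[
\lambda(A_q\cap A_r)\le\psi(q_rr_q)^{-1/2}\ll\psi(UVWd)^{-1/2}.
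\]
Summing over the types with Cauchy--Schwarz, we find that the total is
\[
\ll\psi\sqrt\delta\Big(\sum n_1\Big)^{1/2}\Big(\sum\frac{n_2}d\Big)^{1/2}\le\psi\sqrt\delta\,K^4|\cQ|=\psi|\cQ| .
\]
This proves Lemma \ref{wild}.

\subsection{The proof of Lemma \ref{tame} about tame pairs}

Let $c_0>0$ be a small absolute constant, and assume $C_2\ge2/c_0$. Let $C_3$ be large in terms of $c_0$. Put
\[
\ell=\lfloor c_0k/L^3\rfloor,\qquad S=C_0\sqrt{\ell kL},\qquad M=\lceil e^{C_3L^2}\rceil\ge M_0 .
\]
Then $2\le\ell\le e^L$ and $\ell L=O(T/L)$. For small $c_0$ we also have $S\le T/100$.

\subsubsection*{Reduction to a core}

Let $\Gamma$ be the group generated by the $H_q$ with $q\in\cQ$, and fix a coset $x_0+\Gamma$. A \emph{flag} is a pair $(q,x)$ with $q\in\cQ$ and $x\in A_q\cap(x_0+\Gamma)$. Two flags $(q,x)$ and $(r,x)$ are \emph{adjacent} if $(q,r)$ is tame. Apply the following operations for as long as one of them removes something.
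\begin{enumerate}
\item[(a)] Remove a flag that is adjacent to fewer than $M$ remaining flags.
\item[(b)] If, for some $q$ and some coset $\xi$ of $H_q$, fewer than $\eps q$ flags $(q,x)$ with $x\in\xi$ remain, remove them all.
\end{enumerate}

Suppose that for every $x_0$ all flags are eventually removed. Let $A_q''$ be the set of $x$ for which $(q,x)$ was removed by (a). Only finitely many patterns of flags occur as $x_0$ runs over $[0,1/|\Gamma|)$, and we make the same choices for equal patterns. So $A_q''$ is measurable. It contains a proportion at least $1-\eps$ of every coset of $H_q$ in $A_q$. Counting each adjacent pair at the member removed first gives
\[
\sum_{(q,r)\ \mathrm{tame}}\lambda(A_q''\cap A_r'')\le2M\psi|\cQ|,
\]
as required.

We therefore assume that for some $x_0$ a non-empty set of flags remains, the \emph{core}, and derive a contradiction. A \emph{block} is a coset $\xi=x+H_r$ with $(r,x)$ in the core. It has size $r$ and lies in $A_r$. For at least $\eps r$ of its points $y$ the flag $(r,y)$ is in the core, and we call these its \emph{core points}.

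Let $\cQ'$ be the set of sizes of blocks. Apply \eqref{gcd1} with $z=\ell$ and $x_r=\sqrt r\,\one[r\in\cQ']$. It follows that some $q\in\cQ'$ satisfies
\begin{equation}\label{row}
\sum_{r\in\cQ'}\sqrt{r/q}\;G_\ell(q,r)\le e^S .
\end{equation}
Fix this $q$. After translating all the sets $A_r$ by a common amount, we may assume that $H_q$ is a block and that all blocks lie in $\Gamma$.

For a block $\xi$ of size $r$, the group generated by $H_q$ and $\xi$ has order $[q,r]w$ for some integer $w=w(\xi)$. The set $r\xi$ is a single point of the arc $I_r$. This point determines $\xi$, and its denominator divides $q_rw$. Two such points with $w\le Z^4$ are at least $1/(q_rZ^8)$ apart. Hence
\begin{equation}\label{unique}
\#\{\text{blocks $\xi$ of size $r$ with }w(\xi)\le Z^4\}\le1+\psi q_rZ^8 .
\end{equation}
In particular, there is at most one such block if $\psi q_r\le e^{-k/20}$. Call $\xi$ \emph{regular} if
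\[
\Omega(q_rr_q)\le T,\qquad w(\xi)\le Z,\qquad\psi q_r\le e^{-k/20}.
\]
Regular blocks have distinct sizes. The block $H_q$ is regular, since the existence of a tame pair forces $\psi\le e^{-k/20}$.

\subsubsection*{The walk}

We define masses $P_j(\xi)$ on the regular blocks for $0\le j\le\ell$. Let $P_0$ be the unit mass on $H_q$. Given $P_j$, spread $P_j(\xi)$ evenly over the points of $\xi$. For $\xi$ of size $r$, discard its mass at the following points:
\begin{enumerate}
\item[(i)] the points that are not core points of $\xi$;
\item[(ii)] the points of $A_s$, for each $s$ such that $(r,s)$ is tame and $\gcd(r_s,r_q)>Z^3$;
\item[(iii)] the points outside the set $\xi^*$ given by Lemma \ref{rogers} for the weights $P_j(\xi)/|\xi|$.
\end{enumerate}
At each remaining point $x\in\xi$, choose $M$ core flags $(s,x)$ adjacent to $(r,x)$, and divide the mass equally among the blocks $x+H_s$. Let $P'_{j+1}$ be the resulting mass distribution on blocks, and let $P_{j+1}$ be its restriction to the regular ones.

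We first check that
\begin{equation}\label{keep}
\sum P'_{j+1}\ge\frac\eps2\sum P_j .
\end{equation}
Step (i) leaves a proportion at least $\eps$ of the mass, and (iii) removes a proportion at most $\eps/4$. In (ii), each value $m\le N$ of $r_s$ arises from at most $Z$ integers $s$, by \eqref{list}. Each of these removes a proportion at most $1/m$ of $\xi$. So (ii) removes a proportion at most
\[
Z\sum_{f\mid r_q,\ f>Z^3}\frac{2\log N}f\le\frac{2^{T+1}\log N}{Z^2}\le\frac\eps4 .
\]
This proves \eqref{keep}.

Suppose that a block $\zeta$ of size $s$ receives mass from $\xi$. The order of the group generated by $H_q$ and $\zeta$ divides $w(\xi)[q,r,s]=w(\xi)\gcd(r_s,r_q)[q,s]$. Therefore
\begin{equation}\label{next}
\Omega(q_ss_q)\le2T,\qquad w(\zeta)\le Z^4 .
\end{equation}
Also $q_ss_q$ is $N$-smooth, because $s$ is joined to $q$ by a chain of tame pairs.

\subsubsection*{Two bounds for the mass of a block}

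For $1\le j\le\ell$ and a block $\zeta$ of size $s$, with $w=w(\zeta)$, we claim that
\begin{equation}\label{two}
P_j'(\zeta)\le\Phi_j(q_sw),\qquad P_j'(\zeta)\le\Big(\frac{M_0}M\Big)^j\,\frac sq\,\Phi_j(s_qw).
\end{equation}

For the first bound, fix $y\in\zeta$ and put
\[
R_i=\sum_\xi\frac{P_i(\xi)}{|\xi|}\sum_{x\in\xi}\Phi_{j-1-i}\big(\iota_s(x-y)\big)\qquad(0\le i<j).
\]
Mass at $x$ passes only to blocks through $x$. So Lemma \ref{average}, applied to their translates by $-y$, gives $R_{i+1}\le R_i$. The same lemma gives $R_0\le\Phi_j(\iota_s(H_q-y))=\Phi_j(q_sw)$. Finally, $R_{j-1}$ is the total mass spread onto points of $\zeta$ from $P_{j-1}$, which is at least $P_j'(\zeta)$.

Since $s_qw=\iota_q(\zeta)$, the second bound says that
\[
P_j'(\zeta)/|\zeta|\le q^{-1}(M_0/M)^j\Phi_j(\iota_q(\zeta)).
\]
This holds for $j=0$, with $P_0'=P_0$. Suppose it holds for $j$. By (iii), the total mass remaining at a point $x$ is at most
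\[
M_0\max_{\xi\ni x}P_j(\xi)/|\xi|\le M_0\,q^{-1}(M_0/M)^j\Phi_j(\iota_q(x)).
\]
A block through $x$ receives a proportion at most $1/M$ of this. Summing over $x\in\zeta$ with Lemma \ref{average} gives the bound for $j+1$. This proves \eqref{two}.

Let $\sigma=1/(10L)$. For $p>\ell^2$ we have $\tau_\ell(p^a)\le p^{a/2}$. For $p\le\ell^2$ we have $p^\sigma<1.5$, and so $\tau_\ell(p^a)p^{-a(1-\sigma)}\le(1-1.5/p)^{-\ell}$. Hence $\tau_\ell(w)/w\le e^{O(\ell L)}w^{-\sigma}$. Now take the geometric mean of the two bounds in \eqref{two}, and use \eqref{Phi} and $\tau_\ell(mn)\le\tau_\ell(m)\tau_\ell(n)$. We obtain
\begin{equation}\label{mass}
P_j'(\zeta)\le\Big(\frac{M_0}M\Big)^{j/2}e^{O(\ell L)}\;1.1^{-\Omega(q_ss_q)}\,w^{-\sigma}\,\sqrt{s/q}\;G_\ell(q,s).
\end{equation}

\subsubsection*{The walk stays regular}

We bound the mass that $P_j'$ gives to irregular blocks. All blocks with positive mass satisfy \eqref{next}.

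First consider sizes $s$ with $\psi q_s>e^{-k/20}$. By Lemma \ref{ball} there are at most $e^{-k/5}|\cM|$ of them. By \eqref{two}, each block of such a size has mass at most $\Phi_\ell(q_s)\le\ell^{2T}/q_s\le Z^2/q_s$. By \eqref{unique} and $k\ge100\log\Psi$, their total mass is at most
\[
e^{-k/5}|\cM|\,Z^2\big(\psi e^{k/20}+\psi Z^8\big)\le e^{-k/10}.
\]

For each other size there is at most one block, by \eqref{unique}. If that block is irregular, then $\Omega(q_ss_q)>T$ or $w>Z$, and so $1.1^{-\Omega(q_ss_q)}w^{-\sigma}\le e^{-T/11}$. By \eqref{mass} and \eqref{row}, these blocks have total mass at most $\exp(S+O(\ell L)-T/11)\le e^{-T/20}$.

Since $\ell\log(4/\eps)=O(T/L)$, the two losses together are at most $(\eps/4)^\ell$. With \eqref{keep}, induction gives $\sum P_j\ge(\eps/4)^j$ for all $j\le\ell$. On the other hand, regular blocks have distinct sizes, so \eqref{mass} and \eqref{row} give
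\[
(\eps/4)^\ell\le\sum P_\ell\le(M_0/M)^{\ell/2}e^{S+O(\ell L)}.
\]
Therefore
\[
\log M\le\log M_0+2S/\ell+O(L)\ll c_0^{-1/2}L^2,
\]
which is false for large $C_3$. So there is no core. This proves Lemma \ref{tame}, and with it Proposition \ref{moment}.

\section{Proofs of the results on counting and approximation}\label{sec:final}

\subsection{Proof of Theorem \ref{main}}

For \eqref{L1} we may assume that $N$ is large and that $\Psi:=\Psi(N)\ge1$. Arcs of length at most $1/N$ contribute at most $2$ to the integral. Sort the others into the ranges $(\psi/2,\psi]$, where $\psi=1,\frac12,\frac14,\dots$, and let $\cM$ be the set of denominators in one range. Split $\cM$ into the set where $|\cP(q)|<k_0$ and the sets where $k\le|\cP(q)|<2k$, for $k=k_0,2k_0,4k_0,\dots$. Altogether this gives $O((\log N)^2)$ non-empty sets $\cQ$.

For each of them, with $\mu=\sum_{q\in\cQ}\lambda(A_q)$, there are $A_q^*\subseteq A_q$ such that $f=\sum_{q\in\cQ}\one_{A_q^*}$ satisfies
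\[
\int f\ge(1-2\eps)\mu,\qquad\int f^2\le\mu^2+\exp(O(L^2))\Psi^{1/2}\mu .
\]
For the set where $|\cP(q)|<k_0$ we take $A_q^*=A_q$ and use \eqref{overlap}. Pairs with $\max(q_r,r_q)>N$ contribute at most $\psi|\cQ|$ to the sum of its second terms. The other pairs are covered by \eqref{gcd1}, since $\exp(C_0\sqrt{k_0L})\le\exp(O(L^2))\Psi^{1/2}$. For all the other sets $\cQ$ we use Proposition \ref{moment}.

It follows that $\int(f-\mu)^2\le4\eps\mu^2+\exp(O(L^2))\Psi^{3/2}$, and hence
\[
\int\Big|\sum_{q\in\cQ}\one_{A_q}-\mu\Big|\ll\sqrt\eps\,\mu+\exp(O(L^2))\Psi^{3/4}.
\]
Summing over $\cQ$ bounds the integral in \eqref{L1} by $O(\sqrt\eps\,\Psi)+\exp(O(L^2))\Psi^{3/4}$. By the weighted arithmetic--geometric mean inequality, this is $\ll\sqrt\eps\,\Psi+\exp(O(L^2))$. This proves \eqref{L1}, say with the constant $C=C_4\ge1$.

For \eqref{ae}, put $F(N)=\Psi(N)+\exp(2C_4(\log\log N)^2)$. For large $N$ this function is increasing, has increments at most $2$, and is at most $2N$. For large $j$, let $N_j$ be the least $N\ge3$ with $F(N)\ge e^{\sqrt j}$. By \eqref{L1} and Markov's inequality,
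\[
\lambda\big(\{\alpha:|\cN(N_j,\alpha)-\Psi(N_j)|>F(N_j)/\sqrt j\}\big)\ll j^{-9/2}.
\]
By the Borel--Cantelli lemma, almost every $\alpha$ lies in only finitely many of these sets. Both $\cN$ and $\Psi$ are non-decreasing in $N$, and
\[
\Psi(N_{j+1})-\Psi(N_j)\le F(N_{j+1})-F(N_j)\ll F(N_j)/\sqrt j .
\]
Hence $\cN(N,\alpha)-\Psi(N)\ll F(N)/\log F(N)$ almost everywhere. This gives \eqref{ae} with $C=2C_4$.

\subsection{Proof of Theorem \ref{sharp}: the counterexample}

Let $k$ be a large integer and let $P=\prod_{p\le e^k}p$. Let $\mathcal V$ be the set of divisors of $P$ with exactly $k$ prime factors, and put $\mu=\sum_{v\in\mathcal V}1/v$. Then
\[
|\mathcal V|e^{-k^2}\le\mu\le(\log k+O(1))^k/k!\le1 .
\]
Assign the arc $[0,1/v)$ to the denominator $P/v$. The point $P\alpha/v$ lies in this arc exactly when $v$ divides $\lfloor P\alpha\rfloor$. So the number of solutions is
\[
f(\alpha)=\binom{\omega(\gcd(\lfloor P\alpha\rfloor,P))}{k}.
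\]

Conditionally on $v\mid\lfloor P\alpha\rfloor$, the other primes $p\mid P$ divide $\lfloor P\alpha\rfloor$ independently, with probabilities $1/p$. These probabilities sum to $\log k+O(\log\log k)$. By Chebyshev's inequality, with conditional probability $1-o(1)$ at least $i=\lceil0.99\log k\rceil$ of these primes occur. In that case $f\ge(k/i)^i>R:=\exp(0.95(\log k)^2)$. Summing over $v$, we obtain
\[
\int f\,\one[f\le R]=o(\mu),\qquad\text{while}\qquad\lambda(\{f>R\})\le\mu/R .
\]

Let $J=\lceil\exp(0.9(\log k)^2)/\mu\rceil$. Take $J$ copies of this system, with the denominators multiplied by rapidly increasing integers $t_1,\dots,t_J$. The resulting system has at most $e^{2k^2}$ distinct denominators, and its arcs have total length $J\mu\sim\exp(0.9(\log k)^2)$. Its counting function is $\sum_{m\le J}f(t_m\alpha)$. Since $J\mu/R\to0$, this function divided by $J\mu$ tends to $0$ in measure as $k\to\infty$.

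Concatenate such systems, in increasing order of the denominators. Use values of $k$ growing so fast that fewer than $k$ terms precede the system with parameter $k$. At the end of that system $\log\log N\le2\log k+1$, and so $\exp(\frac15(\log\log N)^2)=o(\Psi(N))$. Along these values of $N$ we have $\cN(N,\cdot)/\Psi(N)\to0$ in measure, and therefore almost everywhere along a subsequence $(N_j)_j$.

\subsection{Proof of Corollary \ref{unif}}

Apply \eqref{L1} to the denominators $a_n$ with $2^{j-1}<n\le2^j$, and to arcs of length $2^{-j}\exp(2C(\log j)^2)$ centred at the $\gamma_n$. The set of $\alpha$ with no solution in this range has measure $O(j^{-10})$. By the Borel--Cantelli lemma, almost every $\alpha$ has a solution for all large $j$. For $2^j\le N<2^{j+1}$, this solution has the required properties with $C'=3C$.

\end{document}
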